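\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\bzs}{\boldsymbol{\sigma}}
\newcommand{\bm}{\boldsymbol{m}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Non-Gaussian Magnetization Transfer and Dynamical Criticality in the Discrete Classical Heisenberg Ferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

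\begin{document}
\maketitle

\begin{abstract}
The distribution of the magnetization carried across a point by a thermal gas of solitons is studied for the integrable space-time discretization of the classical Heisenberg ferromagnet equation, at infinite temperature. The probability that the transfer in a time $t$ exceeds $u$ is shown to be $\exp(-\Theta(u^{3/2}t^{-1/2}))$, uniformly from the typical scale $t^{1/3}$ to the ballistic scale $t$. It follows that the typical fluctuations are not Gaussian, that the scaled cumulant generating function has a singularity of order $|s|^3$, and that Lee--Yang zeros reach the origin at the rate $t^{-1/3}$. This proves the dynamical criticality observed numerically in this model. The proof is based on a maximum principle in the spectral plane, valid up to events of exponentially small probability, and on the instability of a polarized domain.
\end{abstract}

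\section{Introduction}\label{sec:1}

Spin transport in isotropic one-dimensional magnets has recently become accessible to experiment, by neutron scattering, in cold atoms and on superconducting processors \cite{Scheie,Wei,Rosenberg}. At high temperature a small magnetization imbalance spreads over a distance $t^{2/3}$, as in the Kardar--Parisi--Zhang (KPZ) class. The same is found numerically in integrable quantum and classical chains \cite{LZP,Das,KP}. The accepted explanation \cite{GV,DGIV,BGI} attributes the effect to wide and slow solitons of the continuous Heisenberg ferromagnet equation
\begin{equation}\label{eq:HF}
\bm_t=\bm\wedge\bm_{xx},\qquad \bm(x,t)\in\mathbb{S}^2 .
\end{equation}

Demontis, Lombardo, Sommacal, van der Mee and Vargiu \cite{DLSMV} develop the inverse scattering theory of \eqref{eq:HF} from the linear problem $V_x=i\lambda(\bm\cdot\bzs)V$, where $\bzs$ is the vector of Pauli matrices, and obtain its multi-soliton solutions in closed form. Their potentials tend to a constant and have finitely many eigenvalues. A thermal state lies at the opposite extreme: it does not decay, and it contains solitons of every size. We ask how much magnetization such a state carries across a point.

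We work with the integrable space-time discretization of \eqref{eq:HF} due to Krajnik and Prosen \cite{KP}, the classical model on which this question has mainly been studied. Fix $\tau>0$. The \emph{gate} sends a pair of unit vectors $(S,T)$ to
\begin{equation}\label{eq:gate}
S'=\frac{\kappa S+\tau^2T+\tau\,S\wedge T}{\kappa+\tau^2},\qquad T'=S+T-S',\qquad \kappa=\frac{1+S\cdot T}{2}.
\end{equation}
The configuration $(S_n(t+1))_{n\in\Z}$ is obtained from $(S_n(t))_{n\in\Z}$ by applying the gate to every pair $(S_n,S_{n+1})$ with $n+t$ even. Under $\PP$ the initial spins are independent and uniform on $\mathbb{S}^2$. Since the gate conserves $S+T$, there is a unique field $\Gamma$ with $\Gamma(0,0)=0$ and
\begin{equation}\label{eq:Gamma}
\Gamma(n+1,t)-\Gamma(n,t)=S_n(t),\qquad \Gamma(n,t+1)=\Gamma(n,t)\quad\text{for $n+t$ even}.
\end{equation}
The vector $\Gamma(0,t)$ is the net spin that has crossed the origin from right to left. Its third component $M_t$ is the \emph{magnetization transfer}. As $M_{t+1}=M_t$ for even $t$, we consider even times only.

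The law of $M_t$ is at the centre of the debate on the universality class of the Heisenberg magnet. Two-point quantities agree closely with the KPZ predictions \cite{Takeuchi}. However, $M_t$ is symmetric and the KPZ distribution is not. Krajnik, Ilievski and Prosen \cite{KIP}, and the same authors with Schmidt \cite{KSIP}, found numerically that the cumulants of $M_t$ grow faster than $t$, a phenomenon they call \emph{dynamical criticality}. They also found a deviation from the Gaussian law, but a very small one. The kurtosis measured in the quantum experiment \cite{Rosenberg} is likewise close to the Gaussian value. Hydrodynamic and soliton-gas theories are proposed in \cite{DGV,UVGD,KUD}, and the divergence of the diffusion constant is discussed in \cite{IDMP}. We know of no published proof of non-Gaussianity or of dynamical criticality at the isotropic point.

The aim of this paper is to prove both. They follow from a single estimate.

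\begin{theorem}\label{th:main}
There are constants $c,C,t_0>0$, depending only on $\tau$, such that for all even $t\ge t_0$ and all $0\le u\le ct$
\begin{equation}\label{eq:main}
c\,\exp\Big(-C\,\frac{u^{3/2}}{\sqrt t}\Big)\le\PP(M_t\ge u)\le C\,\exp\Big(-c\,\frac{u^{3/2}}{\sqrt t}\Big).
\end{equation}
The upper bound holds for all $u\ge0$.
\end{theorem}

\begin{corollary}\label{cor:main}
With constants depending only on $\tau$, the following hold for large even $t$.
\begin{itemize}
\item[(a)] The laws of $t^{-1/3}M_t$ are tight. Every limit point is symmetric, with tails between $c\,e^{-Cu^{3/2}}$ and $C\,e^{-cu^{3/2}}$. No limit point is Gaussian.
\item[(b)] For real $|s|\le c$,
\[
c\,t|s|^3-C\le\log\EE\,e^{sM_t}\le C\,t|s|^3+C .
\]
Hence no limit point of $t^{-1}\log\EE\,e^{sM_t}$ is analytic at $s=0$.
\item[(c)] The entire function $s\mapsto\EE\,e^{sM_t}$ has no zero in $|s|\le c\,t^{-1/3}$ and has a zero in $|s|\le C\,t^{-1/3}$.
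\item[(d)] The cumulants $c_n(t)$ of $M_t$ satisfy $|c_n(t)|\le C_nt^{n/3}$. For every $m$ there is $m'$ such that
\[
\liminf_{t\to\infty}\ \max_{m\le n\le m'}t^{-n/3}|c_n(t)|>0 .
\]
In particular $\max_{4\le n\le m'}|c_n(t)|/t\to\infty$ for some fixed $m'$.
\end{itemize}
\end{corollary}

The proof uses no reconstruction formula and never locates an individual soliton. The logarithm of the norm of a transfer matrix between two space-time points is subharmonic in the spectral parameter. Applied to all initial points at once, this fact forces an elliptic equation, and the upper bound comes from a maximum principle for that equation. For the lower bound we show that, if the tail were lighter, a polarized domain would be almost stationary. This is incompatible with the flux of solitons through it.

Several ingredients are borrowed. The Lax representation is that of \cite{KP}, and the recovery of $\Gamma$ from it is Sym's formula \cite{Sym}. The use of subharmonicity for matrix products goes back to Herman \cite{Herman} and Craig and Simon \cite{CS}. The block approximation of Appendix \ref{sec:A} is in the spirit of the avalanche principle of Goldstein and Schlag \cite{GS}. The elliptic equation is a potential form of the equation for the effective velocity in a soliton gas \cite{EK}; for the Toda lattice that description has been justified, by following eigenvectors, in \cite{Aggarwal,AN}. The comparison of measures in Section \ref{sec:4} is an elementary instance of Yau's relative entropy method \cite{Yau}.

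In Section \ref{sec:2} we set up the direct scattering theory of the random chain. Section \ref{sec:3} contains the maximum principle and the upper bound, and Section \ref{sec:4} the lower bound. The corollary is derived in Section \ref{sec:5}, and Section \ref{sec:6} lists what remains open. A concentration estimate is proved in Appendix \ref{sec:A}.

\section{Direct scattering theory for the random chain}\label{sec:2}

Constants depend only on $\tau$ unless stated otherwise. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. The operator norm is $\|\cdot\|$, the norm of $L^p(\PP)$ is $\|\cdot\|_p$, and $\DD(z,r)$ is a disc. The imaginary part of the spectral parameter $z$ is always denoted by $y$.

\subsection{Lax representation}

Put $\Sigma=(S+T)/2$ and $D=(S-T)/2$, so that $D\perp\Sigma$ and $|\Sigma|^2=\kappa$. The gate leaves $\Sigma$ fixed, and \eqref{eq:gate} is equivalent to
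\begin{equation}\label{eq:D}
\tau D'-\Sigma\wedge D'=-\tau D-\Sigma\wedge D .
\end{equation}
Thus $D$ is rotated about $\Sigma$ by an angle depending only on $|\Sigma|$. The gate is therefore a bijection which preserves the uniform measure and commutes with rotations. In particular $\PP$ is invariant. From \eqref{eq:D} and $(T\cdot\bzs)(S\cdot\bzs)=S\cdot T+2i(\Sigma\wedge D)\cdot\bzs$ we get, for all $\lambda$,
\begin{equation}\label{eq:Lax}
(\lambda-\tau+iT\cdot\bzs)(\lambda+\tau+iS\cdot\bzs)=(\lambda+\tau+iT'\cdot\bzs)(\lambda-\tau+iS'\cdot\bzs).
\end{equation}

Set $\lambda=\cot z$ and define $\theta_\pm$ by $\cot\theta_\pm(z)=\cot z\pm\tau$ and $\theta_\pm(0)=0$. These are analytic increasing diffeomorphisms of $\R$, with $\theta_\pm(z+\pi)=\theta_\pm(z)+\pi$ and $\theta_\pm(z)=z\mp\tau z^2+O(z^3)$. Fix $y_0\in(0,1)$ so small that they extend holomorphically to a neighbourhood of the strip $|y|\le y_0$, and that $\im\theta_\pm/y$ is positive there. Let
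\[
L_n(t)=\exp\big(i\theta_\pm(z)\,S_n(t)\cdot\bzs\big),\qquad \pm=(-1)^{n+t}.
\]
This is the transfer matrix of the linear problem of \cite{DLSMV} across a cell of constant magnetization. By \eqref{eq:Lax}, a gate on the sites $n,n+1$ does not change $L_{n+1}L_n$. Hence there is a unique field $\Psi(n,t;z)\in SL(2,\C)$ with $\Psi(0,0)=I_2$ and
\begin{equation}\label{eq:Psi}
\Psi(n+1,t)=L_n(t)\Psi(n,t),\qquad\Psi(n,t+1)=\Psi(n,t)\quad\text{for $n+t$ even}.
\end{equation}
For space-time points $P$ and $Q$ define
\[
F(P,Q;z)=\log\big\|\Psi(Q;z)\Psi(P;z)^{-1}\big\| .
\]
This function is nonnegative, symmetric in $P,Q$, and satisfies the triangle inequality. In $z$ it is continuous, subharmonic and $\pi$-periodic. Since $\Psi\in SU(2)$ for real $z$, it vanishes on $\R$ and is invariant under $z\mapsto\bar z$.

\begin{proposition}\label{P:Hopf}
For $0<r<y_0$,
\[
|\Gamma(Q)-\Gamma(P)|\le\frac{2}{\pi r}\int_0^\pi F(P,Q;re^{i\phi})\sin\phi\,\mathrm{d}\phi .
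\]
\end{proposition}
\begin{proof}
By \eqref{eq:Gamma} and \eqref{eq:Psi}, $\Psi(Q)\Psi(P)^{-1}=I_2+iz(\Gamma(Q)-\Gamma(P))\cdot\bzs+O(z^2)$. So $F(P,Q;iy)=y|\Gamma(Q)-\Gamma(P)|+O(y^2)$ for $y>0$. On the upper half of $\DD(0,r)$, $F$ lies below the harmonic function with the same boundary values. The right-hand side is the normal derivative of that function at $0$.
\end{proof}

\subsection{Jost solutions}

Fix $z$ with $0<y<y_0$ and put $s=\im\theta_\pm(z)$. If $w\in\C^2$ is a unit vector and $S$ is uniform, then
\[
\big|e^{i\theta_\pm S\cdot\bzs}w\big|^2=\cosh2s+U\sinh2s,\qquad U\text{ uniform on }[-1,1].
\]
Hence $\log|e^{i\theta_\pm S\cdot\bzs}w|$ is bounded by $s$, its law does not depend on $w$, and its mean is
\[
\gamma_\pm(z)=\gamma_0(\im\theta_\pm(z)),\qquad\gamma_0(s)=s\coth2s-\tfrac12=\tfrac23s^2+O(s^4).
\]
The Lyapunov exponent of the chain is therefore $\gamma=(\gamma_++\gamma_-)/2>0$.

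By the theorem of Oseledets \cite{Oseledets}, almost surely there are two independent vector solutions $\psi_-$ and $\psi_+$ of \eqref{eq:Psi} which, at time $0$, decay as $n\to-\infty$ and as $n\to+\infty$ respectively. They are unique up to scalars and take the place of the Jost solutions. They decay at every time, because $\Psi(n,t)\Psi(n,0)^{-1}$ is bounded in $n$. We normalize $\det(\psi_-,\psi_+)=1$ and put
\[
a=\log|\psi_-|,\qquad b=\log|\psi_+|,\qquad e=a+b\ge0 .
\]
Only the combinations $a(P)-a(Q)$, $b(P)-b(Q)$ and $a(P)+b(Q)$ will occur, and they do not depend on the remaining scalar. No regularity in $z$ beyond measurability will be used.

\begin{proposition}\label{P:static}
Let $t$ be even, and let $x,x'$ denote even integers.
\begin{itemize}
\item[(i)] For $R,s>0$,
\[
\PP\Big(\max_{|x'-x|\le R}|a(x',t)-a(x,t)-\gamma(x'-x)|>s\Big)\le4\exp\Big(-\frac{cs^2}{y^2R}\Big),
\]
and the same holds with $-b$ in place of $a$. The differences inside the maximum have mean zero.
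\item[(ii)] $\PP(e(x,t)>s)=e^{-2s}$ for $s\ge 0$.
\item[(iii)] $a(0,t)-a(-t,0)$ is a sum of $t$ independent variables with mean $\gamma_-$, each bounded by $Cy$.
\end{itemize}
\end{proposition}
\begin{proof}
The direction of $\psi_-(n,t)$ is a function of the spins $S_k(t)$ with $k<n$. So the increments of $a$ along a time slice are independent, with the law found above. Hoeffding's maximal inequality gives (i) for $a$. The argument for $b$ runs from right to left.

The directions of $\psi_-(x,t)$ and $\psi_+(x,t)$ are independent, and they are uniform by rotation invariance. Hence $e^{-2e}$, the squared determinant of the two unit vectors, is uniform on $[0,1]$.

For (iii), apply to the initial spins only the gates in the triangle with vertices $(\pm t,0)$ and $(0,t)$. The result is again a sequence of independent uniform spins. It is unchanged to the left of $-t$, and at the site $k-t$, $0\le k<t$, it holds $S_{k-t}(k+1)$. By \eqref{eq:Psi} these $t$ spins lead from $(-t,0)$ to $(0,t)$, and all of them carry $\theta_-$.
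\end{proof}

For $w\in\C^2$ we have
\[
\Psi(Q)\Psi(P)^{-1}w=\det(w,\psi_+(P))\,\psi_-(Q)-\det(w,\psi_-(P))\,\psi_+(Q).
\]
Therefore
\begin{equation}\label{eq:FG}
\big|e^{a(P)+b(Q)}-e^{a(Q)+b(P)}\big|\le e^{F(P,Q)}\le e^{a(P)+b(Q)}+e^{a(Q)+b(P)} .
\end{equation}
The matrix and its inverse have the same norm, and they exchange $\psi_-(P)$ and $\psi_-(Q)$. Together with \eqref{eq:FG} this gives
\begin{equation}\label{eq:Fa}
0\le F(P,Q)-|a(P)-a(Q)|\le e(P)+e(Q)+1 .
\end{equation}

\subsection{The velocity field}

Define
\[
v=\frac{\gamma_--\gamma_+}{\gamma_-+\gamma_+}\in(-1,1),\qquad W=\frac{8}{\sinh^22y}.
\]
Both $v$ and $\gamma/y^2$ are smooth and periodic up to the real axis, $\gamma\asymp y^2$, and near $z=0$
\begin{equation}\label{eq:small}
\gamma=\tfrac23y^2(1+O(|z|)),\qquad v=4\tau\re z+O(|z|^2).
\end{equation}
One checks that $\gamma_0''=8\gamma_0/\sinh^22s$. The map $\lambda=\cot z$ turns $2|\mathrm{d}z|/\sinh2y$ into $|\mathrm{d}\lambda|/|\im\lambda|$, which is invariant under real translations. Thus $|\theta_\pm'|/\sinh(2\im\theta_\pm)=1/\sinh2y$, and $\Delta\gamma_\pm=W\gamma_\pm$. Consequently
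\begin{equation}\label{eq:velocity}
\Delta\gamma=W\gamma,\qquad\Delta(\gamma v)=v\,\Delta\gamma .
\end{equation}

\section{Transport along the characteristics}\label{sec:3}

Fix $y_1\in(0,y_0/2)$ such that $y^2W\ge1.9$ for $y\le y_1$. Let $t\ge2$ be even. We write $[x]$ for an even integer nearest to $x$, and set
\[
Q=(0,t),\qquad P_x=(x,0),\qquad F_x(z)=F(P_x,Q;z),\qquad X(z)=t\,v(z).
\]
By Proposition \ref{P:static}, $a(P_x)-a(Q)$ has mean $\gamma(x-X)$. The segment from $P_{[X(z)]}$ to $Q$ is thus the characteristic of $z$.

The parameter $H\in[1,t]$ will be the cost of the deviations that we allow. It determines a spectral scale $Y$ and a barrier $\omega$:
\begin{equation}\label{eq:omega}
Y=\Big(\frac Ht\Big)^{1/3},\qquad\omega(z)=\Big(\frac yY\Big)^{9/5}+\omega_0\Big(\frac zY\Big),\qquad\omega_0(\zeta)=\Big(\frac{1+|\zeta|^2}{\im\zeta}\Big)^{1/10}.
\end{equation}
The function $\omega_0^{10}$ is twice the hyperbolic cosine of the hyperbolic distance from $\zeta$ to $i$. It is an eigenfunction of the hyperbolic Laplacian $(\im\zeta)^2\Delta$ with eigenvalue $2$. By concavity of small powers,
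\begin{equation}\label{eq:super}
\omega\ge1,\qquad y^2\Delta\omega\le1.5\,\omega,\qquad y^j|\nabla^j\omega|\lesssim\omega\quad(j\le3).
\end{equation}

\begin{theorem}\label{th:max}
There is a constant $K$ such that, for all even $t$ and all $H\in[1,t]$, with probability at least $1-e^{-H}$,
\[
F_{[X(z)]}(z)\le KH\omega(z)\qquad\text{for all $z$ with }0<y<y_1 .
\]
\end{theorem}

The following picture may help the reader. Without fluctuations we would have $F_x=|f+\gamma(x-X)|$ for some function $f$ independent of $x$. Subharmonicity for every $x$ would then force $\Delta f=Wf$, and $\omega$ is a strict supersolution of this equation. The difficulty is that the relevant $x$ depends on $z$.

\subsection{A mean-value inequality}\label{sub:local}

Fix $z_*$ with imaginary part $y_*\in(0,y_1/2]$, and a large number $\Lambda\ge\omega(z_*)$. Put
\[
\CB=\DD(z_*,y_*/2),\qquad x_*=[X(z_*)],\qquad E=H\Lambda,\qquad E_0=H\Lambda^{0.9},\qquad\delta=\Lambda^{-1}.
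\]
The average over $\CB$ is denoted by $\langle\cdot\rangle$. We have $|\nabla X|+|\nabla^2X|\lesssim t$, and by \eqref{eq:omega}
\begin{equation}\label{eq:N}
ty_*^3\le H\Lambda^{5/3}.
\end{equation}
For large $\Lambda$, all the positions used below lie in the range $|x-x_*|\le H\Lambda^{1.67}y_*^{-2}$. With the maximum taken over even $x$ in this range, define for $z\in\CB$
\begin{align*}
\nu(z)={}&1+e(Q)+e(P_{x_*})+\max_x|a(P_x)-a(P_{x_*})-\gamma(x-x_*)|\\
&+\max_x|b(P_x)-b(P_{x_*})+\gamma(x-x_*)|,
\end{align*}
and let $Z=\{z\in\CB:\nu(z)>E_0\}$. Note that $e(P_x)\le\nu$ throughout the range. We also set
\[
G_x=a(P_x)+b(Q),\qquad G_x'=b(P_x)+a(Q),\qquad f=G_{x_*}-\gamma(x_*-X).
\]
Then $G_x+G'_x=e(P_x)+e(Q)$. By \eqref{eq:Fa}, on $\CB$,
\begin{equation}\label{eq:approx}
G_x=f+\gamma(x-X)+O(\nu),\qquad F_x=|f+\gamma(x-X)|+O(\nu).
\end{equation}

Fix a smooth radial probability density supported in the unit disc. Let $A_r$ be convolution with its dilate to radius $ry_*$. Let $s\in(0,1/64)$ be a constant, to be chosen later. A triple $(z_0,r,M)$ is \emph{admissible} if $z_0$ belongs to a fixed grid of mesh $\delta^2y_*$ in $\DD(z_*,y_*/8)$, if $r\in\{s,\sqrt s\}$, and if $M\in Hy_*^{-2}\Z$ with $|M|\le H\Lambda^{1.1}y_*^{-2}$. There are $O(\Lambda^6)$ admissible triples. We write $u_M=f+M\gamma$.

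\begin{proposition}\label{P:mean}
For $\Lambda\ge\Lambda_0(s)$ there is an event of probability at least $1-\exp(-H\Lambda^{0.1})$ on which
\begin{equation}\label{eq:Z}
\langle 1_Z\,\nu\rangle\le H\Lambda^{-10}
\end{equation}
and the following holds. Suppose that $|f|\le\Lambda(E+\nu)$ on $\CB$. Then, for every admissible triple and either sign,
\begin{equation}\label{eq:mean}
\pm u_M\ge H\Lambda^{0.95}\ \text{ on }\DD(z_0,ry_*)\setminus Z\quad\Longrightarrow\quad\pm(A_\delta u_M-A_ru_M)(z_0)\le CE_0 .
\end{equation}
\end{proposition}

\begin{proof}
By Proposition \ref{P:static},
\[
\PP(\nu(z)>\rho)\lesssim\exp\big(-c\rho^2/(H\Lambda^{1.67})\big)+e^{-c\rho}.
\]
Hence $\EE\langle1_Z\nu\rangle\lesssim E_0\exp(-cH\Lambda^{0.13})$. By Markov's inequality, \eqref{eq:Z} fails with probability at most $\exp(-H\Lambda^{0.11})$. Note that \eqref{eq:Z} implies $\langle1_Z\rangle\le\Lambda^{-10}$.

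Fix an admissible triple. Let $\varphi$ be the compactly supported smooth function with
\[
\int g\,\Delta\varphi=(A_rg-A_\delta g)(z_0)\qquad\text{for all }g,
\]
all integrals being with respect to area. It is the difference of two radial logarithmic potentials. So it is supported in $\DD(z_0,ry_*)$, and
\begin{equation}\label{eq:phi}
0\le\varphi\lesssim\log\Lambda,\qquad\int\big(y_*^{-2}\varphi+y_*^{-1}|\nabla\varphi|+|\Delta\varphi|\big)\lesssim1,\qquad|\nabla^j\varphi|\lesssim(\Lambda/y_*)^j\ \ (j=1,2).
\end{equation}
Let $\ell$ be the least even integer with $\ell\ge\Lambda^{0.01}y_*^{-2}$. Put $x_k=x_*+k\ell$ and $d=E_0y_*^{-2}$, so that $d\ge\ell$. Take a smooth nondecreasing $\chi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and set
\[
\chi_k=\chi\Big(\frac{X+M-x_k}{d}\Big),\qquad\pi_k=\chi_k-\chi_{k+1},\qquad\Theta_k=\varphi\,(\chi_k-1_{k\le0}).
\]
The $\pi_k$ form a partition of unity, and $|x_k-X-M|\le2d$ on the support of $\pi_k$. By \eqref{eq:N}, $ty_*/d\le\Lambda^{23/30}$, and therefore
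\begin{equation}\label{eq:pi}
\sum_k|\Delta(\varphi\pi_k)|\lesssim\Lambda^2y_*^{-2}.
\end{equation}
Define
\[
\CE_a=\sum_k\int\Delta\Theta_k\,\big[a(P_{x_k})-a(P_{x_{k-1}})-\gamma\ell\big],
\]
and define $\CE_b$ in the same way with $-b$ in place of $a$. Proposition \ref{P:noise} in Appendix \ref{sec:A} shows that $|\CE_a|+|\CE_b|\le2E_0$, except with probability $2\exp(-H\Lambda^{0.11})$. Our event is that this holds for all admissible triples and that \eqref{eq:Z} holds.

Consider the upper sign in \eqref{eq:mean}. Each $F_{x_k}$ is subharmonic, so
\begin{equation}\label{eq:sub}
\sum_k\int F_{x_k}\,\Delta(\varphi\pi_k)\ge0 .
\end{equation}
On the support of $\varphi\pi_k$ and outside $Z$, \eqref{eq:approx} gives $G_{x_k}=u_M+O(E_0)\ge\frac12H\Lambda^{0.95}$. Then $G'_{x_k}\le0$, and $|F_{x_k}-G_{x_k}|\lesssim e^{-E_0}$ by \eqref{eq:FG}. On $Z$ we use $|F_{x_k}-G_{x_k}|\lesssim\Lambda(E+\nu)$. By \eqref{eq:Z} and \eqref{eq:pi}, replacing $F_{x_k}$ by $G_{x_k}$ changes the sum in \eqref{eq:sub} by $O(H)$.

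Now $G_{x_k}=G_{x_*}+a(P_{x_k})-a(P_{x_*})$. Summation by parts gives
\[
\sum_k\int G_{x_k}\Delta(\varphi\pi_k)=\int G_{x_*}\Delta\varphi+\CE_a+\int\varphi\sum_k\pi_k\,(x_k-x_*)\,\Delta\gamma .
\]
In the last term, $\sum_k\pi_kx_k=X+M+O(d)$ and $\Delta\gamma=O(1)$. By \eqref{eq:velocity} and \eqref{eq:phi} that term equals $\int\gamma\,(X+M-x_*)\Delta\varphi+O(E_0)$. So the whole expression is $\int u_M\Delta\varphi+O(E_0)$, and \eqref{eq:mean} follows.

For the lower sign, $F_{x_k}$ is replaced by
\[
G'_{x_k}=-G_{x_*}+e(P_{x_*})+e(Q)+b(P_{x_k})-b(P_{x_*}).
\]
The argument is the same, with $\CE_b$ in place of $\CE_a$. The two extra terms contribute at most $(A_r\nu+A_\delta\nu)(z_0)$, which is $O(E_0)$ by \eqref{eq:Z}.
\end{proof}

\subsection{Proof of Theorem \ref{th:max}}

\emph{Step 1: the top of the strip.} For $y_1/4\le y\le2y_1$, Proposition \ref{P:static} and \eqref{eq:Fa} give
\[
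\|F_{[X(z)]}(z)\|_p\lesssim\sqrt{pt}+p\qquad(p\ge1).
\]
Here we compared both $a(Q)$ and $a(P_{[X]})$ with $a(P_{-t})$, and used $t\gamma_-=\gamma(t+X)$.

Let $\rho=(y_1/8)(H/t)^{1/2}$. On a disc of radius $\rho$ the function $X$ varies by $O(\sqrt{Ht})$, and a unit step in $x$ changes $F_x$ by $O(1)$. Apply the sub-mean value property on such discs, and use periodicity. We find that the supremum of $F_{[X(z)]}(z)$ over $y_1/2\le y\le y_1$ is at most a constant times $\sqrt{Ht}$ plus a constant times the largest of $O(t/H)$ averages of $z\mapsto F_{[X(z)]}(z)$ over fixed discs. Take $p=H+1+\log(t/H)$. By Markov's inequality, outside an event of probability $e^{-H}/2$ this supremum is
\[
O(\sqrt{pt}+p)=O\big(H(t/H)^{3/5}\big).
\]
Since $\omega\gtrsim(t/H)^{3/5}$ there, for large $K$ we obtain
\begin{equation}\label{eq:top}
F_{[X(z)]}(z)\le\tfrac12KH\omega(z)\qquad(y_1/2\le y<y_1).
\end{equation}

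\emph{Step 2: the good event.} Choose a set of points $z_*$ in $0<y\le y_1/2$ such that the discs $\DD(z_*,y_*/100)$ cover this strip with bounded overlap. We require the event of Proposition \ref{P:mean} for every $z_*$ and every $\Lambda\in2^{\mathbb N}$ with $\Lambda\ge K\omega(z_*)/2$. By the volume growth of the hyperbolic plane, at most $C\Lambda^{10}$ of the points have $\omega(z_*)\le\Lambda$. So the probability of failure is at most
\[
\sum_{\Lambda\ge K/2}C\Lambda^{10}\exp(-H\Lambda^{0.1})\le e^{-H}/2
\]
for large $K$. The rest of the proof is deterministic.

Let $\CK$ be the supremum of $F_{[X(z)]}(z)/(H\omega(z))$ over $0<y<y_1$. It is finite, because the numerator is bounded for fixed $t$. Suppose that $\CK>K$. Pick $z_1$ where the ratio exceeds $(1-s^3)\CK$. By \eqref{eq:top}, $z_1\in\DD(z_*,y_*/100)$ for some $z_*$. Choose $\Lambda\in2^{\mathbb N}$ with $\Lambda\le\CK\omega(z_*)<2\Lambda$, and use the notation of Subsection \ref{sub:local}. By \eqref{eq:approx},
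\begin{equation}\label{eq:fbound}
|f|\le\CK H\omega+C\nu\lesssim E+\nu\qquad\text{on }\CB .
\end{equation}
By \eqref{eq:Z}, the set $Z$ contributes $O(H)$ to every average below. The constants below do not depend on $s$. We take $K$ so large, given $s$, that $H\Lambda^{0.95}\le s^3E$.

\emph{Step 3: $f$ is almost continuous.} Put $\hat f=A_\delta f$. By \eqref{eq:fbound} there is an admissible $M_0\asymp Ey_*^{-2}$ with $u_{M_0}\ge E$ and $u_{-M_0}\le-E$ outside $Z$. Apply \eqref{eq:mean} with both signs, and use $A_r\gamma-A_\delta\gamma=O(r^2y_*^2)$. For $r=\sqrt s$ this gives
\[
|\hat f-A_{\sqrt s}f|\lesssim sE
\]
at the grid points. The same then holds on all of $\DD(z_*,y_*/8)$, because $|\nabla A_rf|\lesssim E/(ry_*)$ for $r\in\{\delta,\sqrt s\}$. Using this gradient bound once more, we get in that disc
\begin{equation}\label{eq:cont}
|\hat f(z)-\hat f(z')|\lesssim\sqrt s\,E\qquad\text{if }|z-z'|\le sy_* .
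\end{equation}

Next let $z\in\DD(z_*,y_*/8)\setminus Z$ and $x=[X(z)\pm M_0]$. By \eqref{eq:N}, $\gamma$ times the oscillation of $X$ on $\DD(z,\delta y_*)$ is $O(E_0)$. So \eqref{eq:approx} and \eqref{eq:fbound} give $F_x=\pm f+M_0\gamma+O(\nu+E_0)$ on this small disc. Since $F_x(z)\le A_\delta F_x(z)$, the two signs yield
\begin{equation}\label{eq:point}
|f(z)-\hat f(z)|\lesssim E_0 .
\end{equation}

\emph{Step 4: the contradiction.} Let $x=[X(z_1)]$. In the same way,
\[
(1-s^3)\CK H\omega(z_1)\le F_x(z_1)\le A_\delta F_x(z_1)\le A_\delta|f|(z_1)+CE_0 .
\]
So some point of $\DD(z_1,\delta y_*)\setminus Z$ has $|f|\ge(1-s^3)\CK H\omega(z_1)-CE_0$. Let $z_0$ be a nearest grid point to it, and put $\mu=\CK H\omega(z_0)$, so that $\mu\asymp E$. By \eqref{eq:point}, $|\hat f(z_0)|\ge\mu-Cs^3E$. We assume $\hat f(z_0)>0$; the other case is symmetric.

By \eqref{eq:cont} and \eqref{eq:point}, $f\ge\mu-C\sqrt s\,E$ on $\DD(z_0,sy_*)\setminus Z$. On this disc $\gamma$ varies by a factor $1+O(s)$. Hence there is an admissible $M$ with $-M\gamma(z_0)=\mu+O(\sqrt s\,E)$ and $u_M\ge\sqrt s\,E$ on $\DD(z_0,sy_*)\setminus Z$. By \eqref{eq:mean} and \eqref{eq:fbound},
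\[
\mu-Cs^3E\le\CK H\,A_s\omega(z_0)+M\,(A_s\gamma-A_\delta\gamma)(z_0).
\]
For a smooth function $g$ we have $A_sg=g+\alpha s^2y_*^2\Delta g+O(s^3y_*^3\sup|\nabla^3g|)$, with a fixed $\alpha>0$. Therefore
\[
0\le\alpha s^2y_*^2\,\mu\Big(\frac{\Delta\omega}{\omega}-W\Big)(z_0)+Cs^{5/2}E .
\]
By \eqref{eq:super} and the choice of $y_1$, the first term is at most $-cs^2E$. This is a contradiction if $s$ is small enough. We fix such an $s$, and then $K$. \qed

\subsection{The upper bound}

\begin{proposition}\label{P:upper}
There is $c_0>0$ such that, for $1\le H\le c_0t$, with probability at least $1-2e^{-H}$,
\[
\max_{|z|\le Y}F(P_0,Q;z)\le CH\qquad\text{and}\qquad|\Gamma(0,t)|\le CH^{2/3}t^{1/3}.
\]
\end{proposition}
\begin{proof}
Choose $c_0$ so that $2Y<y_1$. For $|z|\le2Y$ we have $|X(z)|\lesssim tY$ by \eqref{eq:small}. As $tY^3=H$, Proposition \ref{P:static} and \eqref{eq:Fa} give $\|F(P_0,P_{[X(z)]};z)\|_H\lesssim H$. So the average of this function over the upper half of $\DD(0,2Y)$ is $O(H)$, except with probability $e^{-H}$. The average of $\omega$ over the same set is $O(1)$. Theorem \ref{th:max} and the triangle inequality show that the average of $F_0$ over $\DD(0,2Y)$ is $O(H)$. The first claim follows by subharmonicity. Proposition \ref{P:Hopf} then gives $|\Gamma(0,t)|\lesssim H/Y=H^{2/3}t^{1/3}$.
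\end{proof}

Taking $H=c\,u^{3/2}/\sqrt t$ proves the upper bound in \eqref{eq:main} for $Ct^{1/3}\le u\le2t$, if $c$ is small. For smaller $u$ the bound is trivial. For larger $u$ the probability vanishes, since $|\Gamma(0,t)|\le2t$.

\section{Instability of a polarized domain}\label{sec:4}

The law of $\Gamma(0,t)$ is rotation invariant, so $\PP(M_t\ge u)\ge\frac14\PP(|\Gamma(0,t)|\ge2u)$. By monotonicity in $u$, the lower bound in \eqref{eq:main} follows from the next statement.

\begin{theorem}\label{th:lower}
There is a constant $C$ such that
\[
\PP(|\Gamma(0,t)|\ge u)\ge\exp(-Cu^{3/2}/\sqrt t)
\]
for all even $t$ and all $u$ with $t^{1/3}\le u\le t/C$.
\end{theorem}

\begin{proof}
Suppose not. Then for each integer $k$ there are $t=t_k$ and $u=u_k$ which violate the statement with $C=k$. We suppress the index $k$. Put
\[
H=\sqrt k\,\frac{u^{3/2}}{\sqrt t},\qquad Y=\Big(\frac Ht\Big)^{1/3},\qquad L=tY=\frac H{Y^2}.
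\]
As $k\to\infty$,
\begin{equation}\label{eq:hyp}
H\to\infty,\qquad Y\to0,\qquad uY=o(H),\qquad\PP(|\Gamma(0,t)|\ge u)\le e^{-\sqrt k\,H}.
\end{equation}
We write $z=Y\zeta$ and $\eta=\im\zeta$. By \eqref{eq:small}, $L\gamma/H\to\bar\gamma$ and $X/L\to4\tau\re\zeta$, where $\bar\gamma=\frac23\eta^2$. Let
\[
\bar g(\zeta)=4\tau\,\bar\gamma\re\zeta .
\]

\emph{Step 1: the tilted measure.} Fix a large number $\beta$. Let $w=[L/\beta]$ and $h=3\beta Y$. Let $N(t)$ be the third component of $\sum_{0\le n<w}S_n(t)$, and define $\QQ$ by
\[
\frac{\mathrm{d}\QQ}{\mathrm{d}\PP}=\frac{e^{hN(0)}}{\EE\,e^{hN(0)}} .
\]
Under $\QQ$ the initial spins are still independent. Those outside $[0,w)$ are uniform, and those inside have mean $\bar h\,e_3$, where $\bar h=(1+o(1))\beta Y$. The second moment of the density is at most $e^{Cwh^2}\le e^{C\beta H}$. So, for every event $\mathcal A$,
\begin{equation}\label{eq:CS}
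\QQ(\mathcal A)\le e^{C\beta H}\,\PP(\mathcal A)^{1/2}.
\end{equation}
The difference $N(t)-N(0)$ is the difference of the transfers across $w$ and across $0$. By \eqref{eq:hyp} and \eqref{eq:CS}, $|N(t)-N(0)|\le2u$ with $\QQ$-probability tending to one. On this event $e^{hN(0)}\le e^{2hu}e^{hN(t)}$, and $hu=o(H)$. Since $\PP$ is invariant, for every set $\mathcal A$ of configurations
\begin{equation}\label{eq:frozen}
\QQ(S(t)\in\mathcal A)\le e^{o(H)}\,\QQ(S(0)\in\mathcal A)+o(1).
\end{equation}
This is the only use of the assumption that the theorem fails.

\emph{Step 2: laws of large numbers.} For $x\le0$ let $p_x=([xL],0)$ and $q_x=([xL],t)$. We denote by $o(1)$ any function of $\zeta$ which tends to zero in $\QQ$-probability at each fixed $\zeta$ with $\eta>0$.

At time $0$, the increments of $a$ to the left of the origin have the same law under $\QQ$ as under $\PP$. So do $e(p_x)$ and $e(P_w)$, because in each case one of the two independent directions is uniform. By Proposition \ref{P:static}, for fixed $\zeta$ and $\varepsilon>0$ the events
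\[
|a(p_x)-a(p_0)-\gamma\,[xL]|>\varepsilon H,\qquad e(p_x)>\varepsilon H
\]
have $\QQ$-probability $O(e^{-c'H})$, with $c'>0$ independent of $k$. By \eqref{eq:frozen}, the same events at time $t$ have probability tending to zero. Put
\[
g_k(\zeta)=\frac{a(q_0)-a(p_0)}{H},\qquad\kappa_k(\zeta)=\frac{F(P_0,P_w;Y\zeta)}{H}.
\]
Then \eqref{eq:Fa} gives, for $x,x'\le0$,
\begin{equation}\label{eq:LLN1}
H^{-1}F(p_{x'},q_x;Y\zeta)=|g_k+(x-x')\bar\gamma|+o(1).
\end{equation}
This remains true for a convergent deterministic sequence of values $x'\le0$.

The direction of $\psi_-(P_0)$ is uniform and independent of the spins in $[0,w)$. Hence $a(P_w)-a(P_0)$ differs from $F(P_0,P_w)$ by a variable that is bounded in probability. Therefore
\begin{equation}\label{eq:LLN2}
H^{-1}F(P_w,q_0;Y\zeta)=|\kappa_k-g_k|+o(1).
\end{equation}

We now apply Theorem \ref{th:max}, translated by $[xL]$, with $C'\beta H$ in place of $H$. If $C'$ is large, \eqref{eq:CS} shows that its conclusion holds with $\QQ$-probability tending to one. Combined with \eqref{eq:LLN1} for $x'\to x+4\tau\re\zeta$, this yields
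\begin{equation}\label{eq:growth}
|g_k-\bar g|\le K_\beta\big(\eta^{9/5}+\omega_0(\zeta)\big)+o(1)\qquad\text{if }x+4\tau\re\zeta<0 .
\end{equation}
The constant $K_\beta$ does not depend on $x$, and $x$ may be taken as negative as we like. So \eqref{eq:growth} holds for every $\zeta$.

\emph{Step 3: the polarized domain.} For $0\le n<w$ and $y>0$ we have $L_n^\dagger L_n=\exp(-2\im\theta_\pm\,S_n\cdot\bzs)$. Thus $\|\EE_\QQ L_n^\dagger L_n\|\le1+2\bar hy+C|z|^2$. By independence,
\begin{equation}\label{eq:second}
\EE_\QQ\,e^{2F(P_0,P_w;z)}\le2\exp\big(2w\bar hy+Cw|z|^2\big).
\end{equation}
Since $w\bar h=(1+o(1))H/Y$ and $wY^2=(1+o(1))H/\beta$, it follows that
\begin{equation}\label{eq:kup}
\kappa_k(\zeta)\le\eta+C|\zeta|^2/\beta+o(1).
\end{equation}
The standard deviation of $N(0)$ is at most $\sqrt w=o(H/Y)$. So $|\Gamma(P_w)-\Gamma(P_0)|\ge(1-o(1))H/Y$ in $\QQ$-probability. Let $\DD^+$ be the upper half of the unit disc. Integrating Proposition \ref{P:Hopf} over the radius, we get
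\begin{equation}\label{eq:klow}
\int_{\DD^+}(\kappa_k-\eta)\,\frac{\eta}{|\zeta|}\ge-o(1).
\end{equation}

\emph{Step 4: passage to the limit.} The function $\kappa_k$ and the left-hand sides of \eqref{eq:LLN1} and \eqref{eq:LLN2} are nonnegative and subharmonic on discs which exhaust $\C$. Their $L^1$ norms on any fixed disc are bounded in $\QQ$-probability. Indeed, for $F(p_x,q_x)$ this follows from Proposition \ref{P:upper} and \eqref{eq:CS}. For $F(p_x,p_{x'})$ it follows from Proposition \ref{P:static}, and for $\kappa_k$ from \eqref{eq:second}. The triangle inequality covers the remaining cases.

Restrict $x$ and $x'$ to rational values. By Fubini's theorem and a diagonal argument, we can choose one realization for each large $k$ with two properties: all these subharmonic functions are bounded in $L^1_{\rm loc}(\C)$, and all the errors $o(1)$ above tend to zero locally in measure. Along a subsequence the subharmonic functions converge in $L^1_{\rm loc}(\C)$. Let $\kappa_\beta$ be the limit of $\kappa_k$. By \eqref{eq:LLN1}, $|g_k|$ and $|g_k+\bar\gamma|$ converge locally in measure, so $g_k$ converges to some $g$. In the sense of distributions on $\eta>0$,
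\begin{equation}\label{eq:limit}
\Delta|g+\xi\bar\gamma|\ge0\quad\text{for all rational }\xi,\qquad\Delta|\kappa_\beta-g|\ge0 .
\end{equation}
Moreover $|g-\bar g|\le K_\beta(\eta^{9/5}+\omega_0)$.

\emph{Step 5: $g=\bar g$.} The function $g$ is locally bounded. Taking $\xi$ large of either sign in \eqref{eq:limit} shows that $\Delta g$ is locally bounded, so $g$ is continuous. Near a given point, take $\xi$ slightly larger than the value of $-g/\bar\gamma$ at that point. Then $g+\xi\bar\gamma>0$ nearby, and so $\Delta g\ge-\xi\Delta\bar\gamma$. A slightly smaller $\xi$ gives the reverse inequality. Hence
\[
\Delta g=\frac g{\bar\gamma}\,\Delta\bar\gamma=\frac{2g}{\eta^2},
\]
and in particular $g$ is smooth. The function $\bar g$ solves the same equation.

The function $B=\eta^{1.9}+\omega_0^2$ satisfies $\eta^2\Delta B<2B$. The ratio $(g-\bar g)/B$ tends to zero outside compact subsets of the half-plane. Suppose that it had a positive maximum $m$. At the maximum point we would have $g-\bar g=mB$ and $\Delta(g-\bar g)\le m\Delta B$, that is $2B\le\eta^2\Delta B$. This is false. A negative minimum is excluded in the same way. So $g=\bar g$.

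\emph{Step 6: the contradiction.} We have shown that $|\kappa_\beta-\bar g|$ is subharmonic. By \eqref{eq:kup} and \eqref{eq:klow},
\[
\int_{\DD^+}|\kappa_\beta-\eta|\,\frac\eta{|\zeta|}\lesssim\frac1\beta .
\]
Letting $\beta\to\infty$, we conclude that $|\eta-\bar g|$ is subharmonic in $\DD^+$. But near $\zeta=\varepsilon+i/2$, with $\varepsilon>0$ small, this function equals $\eta-\bar g$. Its Laplacian there is $-\frac{16}3\tau\re\zeta<0$. This contradiction proves the theorem.
\end{proof}

The proof of Theorem \ref{th:main} is complete.

\section{Cumulants and Lee--Yang zeros}\label{sec:5}

We now prove Corollary \ref{cor:main}. Part (a) is immediate from \eqref{eq:main} and rotation invariance. A Gaussian law, degenerate or not, cannot have tails bounded below by $c\,e^{-Cu^{3/2}}$.

For (b), the upper bound in \eqref{eq:main} gives $\EE\exp(c_1|M_t|^{3/2}/\sqrt t)\le C$ for some $c_1>0$. By Young's inequality, $|sM_t|\le c_1|M_t|^{3/2}/\sqrt t+Ct|s|^3$. Hence
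\begin{equation}\label{eq:mgf}
|\EE\,e^{sM_t}|\le Ce^{Ct|s|^3}\qquad\text{for all }s\in\C .
\end{equation}
For small $s>0$, use the lower bound in \eqref{eq:main} with $u=\varepsilon s^2t$. It gives
\[
\log\EE\,e^{sM_t}\ge(\varepsilon-C\varepsilon^{3/2})\,s^3t-C,
\]
and we fix $\varepsilon$ small. Negative $s$ follow by symmetry. A function comparable to $|s|^3$ on a real neighbourhood of $0$ is not analytic there.

For (c), let $\phi_t(s)=\EE\exp(s\,t^{-1/3}M_t)$. By \eqref{eq:mgf} these functions form a normal family. Since $\phi_t(0)=1$, they have no zeros in a fixed disc about the origin. Let $\phi$ be any limit as $t\to\infty$. It is even and entire, of order at most $3$. By (b),
\[
c|s|^3-C\le\log\phi(s)\le C|s|^3+C\qquad\text{for all real }s .
\]
If $\phi$ had no zero, then by Hadamard's theorem $\log\phi$ would be an even polynomial of degree at most $3$, hence at most $2$. This contradicts the lower bound. So every limit has a zero. By Hurwitz's theorem and normality, there is one disc in which $\phi_t$ has a zero for all large $t$.

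For (d), the numbers $t^{-n/3}c_n(t)$ are the derivatives of $\log\phi_t$ at $0$. They are bounded by Cauchy's estimates. Suppose that the second claim failed for some $m$. A diagonal sequence would give a limit $\phi$ for which all derivatives of $\log\phi$ at $0$ of order at least $m$ vanish. Then $\phi$ would be the exponential of a polynomial and would have no zero, which we have just excluded. \qed

\section{Conclusions and outlooks}\label{sec:6}

We have determined the probability of a large magnetization transfer in the discrete isotropic Heisenberg ferromagnet, up to constants in the exponent, on all scales between $t^{1/3}$ and a small multiple of $t$. The near-Gaussian shape seen in simulations is therefore not exact. Both tails have the exponent $3/2$, and the cumulant generating function is singular at zero counting field. The lower bound also identifies an event of the optimal order of cost. A transfer $u$ is produced by a domain with magnetization density of order $(u/t)^{1/2}$ and width of order $(ut)^{1/2}$.

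Several questions are not answered here. The constants in the two bounds do not match, and we have not proved that the rate function exists. We do not determine the sign of the fourth cumulant. Tail exponents alone do not distinguish the law of the transfer from the symmetric two-mode law proposed in \cite{DGV}. Finally, the theorem concerns discrete time and infinite temperature. These assumptions give the independent increments and the light cone of Proposition \ref{P:static}, and the explicit identity \eqref{eq:velocity}. Substitutes for them would be needed to treat the continuous-time chain, or equation \eqref{eq:HF} itself, at finite temperature.

\appendix
\section{Proof of the concentration estimate}\label{sec:A}

We use the notation of the proof of Proposition \ref{P:mean}.

\begin{proposition}\label{P:noise}
For large $\Lambda$ and every admissible triple,
\[
\PP(|\CE_a|>E_0)\le\exp(-H\Lambda^{0.11}).
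\]
The same holds for $\CE_b$.
\end{proposition}

The second derivatives of $\Theta_k$ are large. The idea is to replace the increments of $a$ by differences of subharmonic functions which depend on few spins. Their Laplacians are measures of small mass, and so only $\sup|\Theta_k|$ enters the main term.

\begin{proof}
We treat $\CE_a$; the proof for $\CE_b$ is its mirror image. Put $B=\Lambda^{0.01}$, so that $\gamma\ell\asymp B$ on $\CB$. The number of indices with $\Theta_k\ne0$ is $n\lesssim H\Lambda^{1.66}$.

\emph{The test functions.} We have $|\Theta_k|\lesssim\log\Lambda$, and we claim that
\begin{equation}\label{eq:A}
\int|\Delta\Theta_k|\le A,\qquad\text{where }A=C\Lambda^{23/30}.
\end{equation}
By \eqref{eq:phi}, all terms of $\int|\Delta\Theta_k|$ are $O(1+ty_*/d)$, except possibly $d^{-2}\int\varphi\,|\chi''|\,|\nabla X|^2$. Let $\tilde\chi$ be a bounded primitive of $|\chi''|$. After integration by parts, that term equals
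\[
-\frac1d\int\tilde\chi\Big(\frac{X+M-x_k}{d}\Big)\operatorname{div}(\varphi\nabla X)=O(ty_*/d).
\]
This proves \eqref{eq:A}.

\emph{Local approximation.} Write $F_{j,k}=F(P_{x_j},P_{x_k})$, and let
\[
V_k=F_{k-2,k}-F_{k-2,k-1},\qquad r_k=a(P_{x_k})-a(P_{x_{k-1}})-V_k .
\]
Let $\mathcal F_k$ be generated by the initial spins to the left of $x_k$, and fix $z\in\CB$. Let $T_1$ and $T_2$ be the transfer matrices from $x_{k-2}$ to $x_{k-1}$ and to $x_k$. Let $w$ be the unit vector along $\psi_-(P_{x_{k-2}})$. Then
\[
r_k=\log\frac{|T_2w|}{\|T_2\|}-\log\frac{|T_1w|}{\|T_1\|}.
\]
The pair $(T_1,T_2)$ is independent of $\mathcal F_{k-2}$, and its law is invariant under conjugation by $SU(2)$. So the conditional law of $r_k(z)$ given $\mathcal F_{k-2}$ equals its unconditional law.

Each ratio $|T_jw|/\|T_j\|$ lies between $1$ and the modulus of the component of $w$ along the top singular direction of $T_j$. The square of this modulus is uniform on $[0,1]$. Hence $\PP(|r_k|>\rho)\le2e^{-2\rho}$.

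By Proposition \ref{P:static}, outside an event of probability $Ce^{-cB}$, the increments of $a$ and of $-b$ over both blocks are at least $\gamma\ell/2$. In that case \eqref{eq:FG} gives
\[
F_{k-2,j}=a(P_{x_j})+b(P_{x_{k-2}})+O(e^{-\gamma\ell})\qquad(j=k-1,\,k),
\]
and so $|r_k|\lesssim e^{-cB}$. Combining the two bounds with the Cauchy--Schwarz inequality, we get
\[
\EE\big[e^{|r_k(z)|/2}\,\big|\,\mathcal F_{k-2}\big]\le1+Ce^{-cB}.
\]

Put $\rho_k=\int|\Delta\Theta_k|\,|r_k|$, which is $\mathcal F_k$-measurable. By \eqref{eq:A} and Jensen's inequality,
\[
\EE\big[e^{\rho_k/(2A)}\,\big|\,\mathcal F_{k-2}\big]\le1+Ce^{-cB}.
\]
For large $\Lambda$ we have $nAe^{-cB}\le H$. Iterating over the indices of each parity, we obtain $\sum_k\EE\rho_k\lesssim H$ and
\begin{equation}\label{eq:rho}
\PP\Big(\sum_k\rho_k>E_0/3\Big)\le2\exp\big(CH-cE_0/A\big)\le2\exp\big(-cH\Lambda^{2/15}\big).
\end{equation}

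\emph{The main term.} Let $\xi_k=\int V_k\,\Delta\Theta_k$. The increments of $a$ have mean $\gamma\ell$. Therefore
\begin{equation}\label{eq:split}
\Big|\CE_a-\sum_k(\xi_k-\EE\xi_k)\Big|\le\sum_k(\rho_k+\EE\rho_k).
\end{equation}
The variable $\xi_k$ depends only on the spins in $[x_{k-2},x_k)$. So the $\xi_k$ with indices of one parity are independent.

If $F\ge0$ is subharmonic on $\CB$, then the mass of $\Delta F$ on $\DD(z_*,y_*/4)$ is $O(\langle F\rangle)$, as one sees by testing against a cutoff function. The support of $\Theta_k$ lies in that disc. Hence
\[
|\xi_k|=\Big|\int\Theta_k\,\mathrm{d}(\Delta V_k)\Big|\lesssim\log\Lambda\;\langle F_{k-2,k}+F_{k-2,k-1}\rangle .
\]
By \eqref{eq:Fa}, Proposition \ref{P:static} and Jensen's inequality, $\EE\exp\big(|\xi_k|/(CB\log\Lambda)\big)\le2$. Bernstein's inequality, applied to each parity, gives
\begin{align*}
\PP\Big(\Big|\sum_k(\xi_k-\EE\xi_k)\Big|>\frac{E_0}3\Big)
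&\le4\exp\Big(-c\min\Big\{\frac{E_0^2}{nB^2\log^2\Lambda},\ \frac{E_0}{B\log\Lambda}\Big\}\Big)\\
&\le4\exp\Big(-\frac{cH\Lambda^{0.12}}{\log^2\Lambda}\Big).
\end{align*}
Together with \eqref{eq:rho} and \eqref{eq:split}, this proves the proposition.
\end{proof}

\end{document}
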